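\documentclass[conference,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{braket}
\usepackage{cite}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Breaking the Superpolynomial Barrier in Private Simultaneous Messages with Quantum Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies private simultaneous messages with entangled senders. Each of $k$ parties holds an $n$-bit input and sends one message to a referee, who must learn $F(x_1,\ldots,x_k)$ and nothing else. It has been open, with or without quantum resources, whether polynomial communication suffices for every function $F$. The best known general bound is quasipolynomial. We show that the answer is yes for every fixed $k$ when the parties, but not the referee, share entanglement. Every Boolean function has a perfectly correct and perfectly private protocol with $O(k^3(n+1)^{k-1})$ classical bits. For two parties, $4n+2$ bits or $2n+2$ qubits suffice, so the worst-case cost is $\Theta(n)$. In particular, \textit{a private protocol needs only two more qubits than sending both inputs in the clear}, whereas almost all functions need $(3-o(1))n$ qubits without entanglement. The referee does not even have to know $F$, a property that has exponential cost without entanglement. The shared state is finite, but has exponentially many qubits.
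\end{abstract}

\section{Introduction}
The private simultaneous messages (PSM) model of Feige, Kilian and Naor \cite{FKN,IK} is the simplest setting for information-theoretically secure computation. There are $k$ parties with $n$-bit inputs. Each sends a single message to a referee, who should recover a function of the inputs (\textit{correctness}) and learn nothing more (\textit{privacy}). Without privacy, $kn$ bits always suffice. The central question is how much privacy adds for the worst function. For three decades the general upper bounds were exponential in $n$ \cite{FKN,BIKK,BKN,AL}, and only very recently have they become quasipolynomial \cite{quasi}. For two parties, the known lower bounds are linear \cite{AHMS}.

Entanglement can reduce communication even when the receiver holds no part of it. In the distributed form of superdense coding \cite{BW,SH,Nsum}, the senders act locally on a shared state, and the receiver obtains sums of their data without the summands. Hu \emph{et al.}~\cite{Hu} used entanglement among the senders to remove the storage--bandwidth tradeoff of regenerating codes in a range of parameters. For PSM, Kawachi and Nishimura \cite{KN} introduced the entangled model and found savings for particular functions. Later protocols are efficient for functions with shallow quantum circuits \cite{ABMSV,GMPY}, and Girish \emph{et al.}~\cite{GMPY} ask for polynomial cost at logarithmic depth. For the weaker task of conditional disclosure of secrets, polynomial quantum communication is now known to suffice for all functions \cite{May}. To our knowledge, no such bound was known in any version of PSM, even for $k=2$.

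We bring the resource of \cite{Hu} to this problem. The state used in superdense coding is a uniform superposition over a subgroup of an abelian group. We replace it by a signed superposition over a subgroup of a nonabelian group built from the function. Local measurements on this state turn an \textit{arbitrary} function into a sum of low-degree polynomials, one known to each party. That sum is cheap to deliver privately.

This gives polynomial communication for all functions and every fixed $k$. For $k=2$, it determines the worst-case cost within a factor $2+o(1)$, and distributed superdense coding then brings the cost below the known lower bound for unentangled protocols. We do not obtain a polynomial bound when $k$ grows with the input length. Complete proofs are given in the appendices.

\textit{Notation:}
We write $[k]=\{1,\ldots,k\}$, and $\cX=(\Ft^n)^k$ for the set of inputs $x=(x_1,\ldots,x_k)$. The standard inner product is $\ip{\cdot}{\cdot}$, and logarithms are to base two. A function $\cX\to\Ft$ is \textit{multi-affine} if it is affine in each $x_i$ when the other inputs are fixed. Equivalently, it is a sum of monomials that contain at most one bit of each party.

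\section{Problem Statement \& Classical Results}
\subsection{System Model}
Fix $k\geq2$, $n\geq 1$ and $F:\cX\to\Ft$. Party $i$ knows $F$ and $x_i$, and sends one message to the referee. The parties do not communicate with each other. Let $\rho(x)$ be the joint state of the messages. A protocol must meet two requirements:
\begin{itemize}
\item \textbf{(Correctness)} For every $x$, the referee outputs $F(x)$ with probability one.
\item \textbf{(Privacy)} There are states $\rho_0,\rho_1$ such that $\rho(x)=\rho_{F(x)}$ for every $x$.
\end{itemize}
The \textit{cost} is the total length of the messages. As usual, the correlation set up in advance is not counted.

\subsubsection{Unassisted Protocols}
The parties share a random string that is hidden from the referee. The least cost is denoted by $C(F)$ for classical messages and by $Q(F)$ for quantum messages.

\subsubsection{Entanglement-Assisted Protocols}
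These protocols have three stages.
\begin{enumerate}[label=\alph*)]
\item \textbf{(Setup)} Before the inputs arrive, the parties share a finite-dimensional state, which may depend on $F$. The referee holds no part of it.
\item \textbf{(Encoding)} Party $i$ applies an operation chosen by $x_i$ to its share, and sends the output to the referee.
\item \textbf{(Decoding)} The referee measures the messages and outputs a bit.
\end{enumerate}
The least cost is denoted by $C^*(F)$ for classical messages and by $Q^*(F)$ for quantum messages, so $Q^*(F)\leq C^*(F)$. The shared state can also supply shared randomness. These are the zero-error versions of the models in \cite{KN,GMPY}.

A family of protocols, one for each $F$, is \textit{universal} if the message spaces, the referee's measurement and the states $\rho_0,\rho_1$ do not depend on $F$. The referee then need not know $F$, and learns only the bit $F(x)$ about the pair $(F,x)$.

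\subsection{Classical Results}
Every two-party function has $C(F)=O(2^{n/2})$ \cite{BIKK}. For $k$ parties, $C(F)=O(k^32^{kn/2})$ \cite{BKN}, and $C(F)=O_k(2^{(k-1)n/2})$ for infinitely many $k$ \cite{AL}. The recent preprint \cite{quasi} gives protocols of quasipolynomial size.

In the other direction, a $1-o(1)$ fraction of all two-party functions satisfy
\begin{align}
\mathrm{[Unassisted]}:\quad Q(F)\geq 3n-2\log n-O(1). \label{eq:KN}
\end{align}
This is \cite[Theorem~1]{KN}, which extends the classical bound of \cite{AHMS} to quantum messages.

\begin{remark}
The inputs have only $2n$ bits in total. Thus, without entanglement, a private protocol for a typical function must be longer than its input by a constant factor. We show next that this is no longer true for entangled parties.
\end{remark}

\section{Main Results}

\begin{theorem}\label{thm:main}
Every function $F:(\Ft^n)^k\to\Ft$ satisfies
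\begin{align}
\mathrm{[Entangled]}:\quad C^*(F)\leq k(k+1)^2(n+1)^{k-1}. \label{eq:main}
\end{align}
When $k=2$,
\begin{align}
C^*(F)\leq 4n+2,\qquad Q^*(F)\leq 2n+2. \label{eq:two}
\end{align}
All three bounds are attained by universal protocols.
\end{theorem}

Theorem~\ref{thm:main} is proved in Appendix~\ref{app:psm}. Its main ingredient is the following statement, which involves no communication.

\begin{theorem}\label{thm:share}
For every $F:\cX\to\Ft$, there are a finite-dimensional shared state and local measurements with the following property. Party $i$ measures according to $x_i$ and obtains a multi-affine function $\alpha_i$, and for every $x$,
\begin{align}
\alpha_1(x)+\cdots+\alpha_k(x)=F(x) \label{eq:share}
\end{align}
with probability one.
\end{theorem}

The proof occupies Appendices~\ref{app:order} and~\ref{app:share}. The next remark outlines it.

\begin{remark}
The Bell pair $(\ket{00}+\ket{11})/\sqrt2$ is a superposition over a subgroup of $\Ft\times\Ft$. For this reason, shifts applied by two senders matter only through their sum. We use a state of the same form,
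\begin{align}
\ket{\Psi}=\frac{1}{\sqrt{|H|}}\sum_{h\in H}\chi(h)\ket{h_1}\cdots\ket{h_k}. \label{eq:state}
\end{align}
Here $H$ is a subgroup of a product $G_1\times\cdots\times G_k$ of finite groups. It has one generator $(g_1(x),\ldots,g_k(x))$ for each input $x$, and $\chi$ is a character that takes the value $(-1)^{F(x)}$ on that generator.

The groups must meet two competing demands. For fixed $x_i$, the elements $g_i(x)$ must commute and obey all linear relations of multi-affine functions. Party $i$ can then measure all of them together, and the outcome has a short description. On the other hand, no relation that holds in all $k$ groups may contradict $\chi$.

We meet both demands with move-to-front operations on a list, of which each party tracks only a part. The construction uses two fields. Products of parities span \textit{all} functions over $\mathbb{Q}$, but only the multi-affine functions over $\Ft$.
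\end{remark}

The following converse bounds come from standard arguments, given in Appendix~\ref{app:converse}. Call $F$ \textit{nondegenerate} if, for every $i$, any two values of $x_i$ give different outputs for some choice of the other inputs. The equality function is an example.

\begin{theorem}\label{thm:converse}
\begin{enumerate}[label=(\roman*)]
\item If $F$ is nondegenerate, then $C^*(F)\geq kn$ and $Q^*(F)\geq kn/2$.
\item Every universal unassisted family costs at least $2^{(k-1)n}$, even with quantum messages.
\end{enumerate}
\end{theorem}

Comparing (\ref{eq:two}) with part (i) and with (\ref{eq:KN}) gives two corollaries.

\begin{corollary}\label{cor:linear}
Every nondegenerate two-party function satisfies
\begin{align}
2n\leq C^*(F)\leq 4n+2,\quad n\leq Q^*(F)\leq 2n+2.
\end{align}
Hence the worst-case two-party cost is $\Theta(n)$.
\end{corollary}

\begin{corollary}\label{cor:almost}
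A $1-o(1)$ fraction of all two-party functions satisfy
\begin{align}
\frac{Q^*(F)}{Q(F)}\leq\frac23+o(1).
\end{align}
\end{corollary}

\begin{remark}
The separations in \cite{KN} concern specially chosen functions, while Corollary~\ref{cor:almost} covers almost all functions. For universal protocols and fixed $k$, the gain is exponential: the cost falls from at least $2^{(k-1)n}$ to $O(n^{k-1})$. In particular, shared randomness cannot replace the entanglement in our construction.
\end{remark}

\begin{remark}
In conditional disclosure of secrets, the referee knows $x$ and should learn a secret bit $s$ of party~1 exactly when $F(x)=1$. Applying Theorem~\ref{thm:main} to $s\cdot F(x)$ solves this task with $4n+6$ classical bits for two parties, and with $O(n^{k-1})$ bits for fixed $k$. This is incomparable with the protocol presented in \cite{May}, which sends quantum messages but needs only polynomial shared randomness.
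\end{remark}

The bound (\ref{eq:main}) is exponential in $k$. A variant of the construction, proved in Appendix~\ref{app:many}, keeps the cost of universal protocols subexponential for any number of parties.

\begin{theorem}\label{thm:many}
Let $m=kn$. There is a universal entanglement-assisted family with classical messages and cost $2^{O(\sqrt{m\log m})}$, where the implied constant is absolute.
\end{theorem}

\begin{remark}[\textbf{What remains open}]
Theorem~\ref{thm:many} should be compared with Theorem~\ref{thm:converse}(ii). If universality is not required, it does not improve on a quasipolynomial bound. We do not know whether cost polynomial in both $k$ and $n$ is possible, and we do not settle the unassisted problem. Also, our bounds concern communication only. For fixed $k$, the state in Theorem~\ref{thm:main} has $O(n2^{kn})$ qubits, and the parties' measurements are not claimed to be efficient.
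\end{remark}

\section{Illustrative Examples}

\begin{example}($k=2$)
Let $n=2$, and let $F$ be the product of all four input bits. Index the rows of a $4\times4$ grid by $x_1$ and the columns by $x_2$. A function on $\Ft^2$ is affine exactly when its four values have even parity. So (\ref{eq:share}) asks party~1 to fill its row and party~2 to fill its column, each with even parity. The two must agree on their common cell, unless it is the cell $(11,11)$, where they must disagree.

No classical strategy does this. It would give two fillings of the whole grid, both of even parity, that differ in exactly one cell. The task is a variant of the Mermin--Peres magic square \cite{Mermin,Peres}. Theorem~\ref{thm:share} says that entangled parties can realize \textit{any} pattern of disagreements on a $2^n\times2^n$ grid, with each row or column described by only $n+1$ bits.

The referee's part is the same for every $F$. It measures $n+1$ pairs of qubits in the Bell basis, reads off $A,B\in\Ft^n$ and $c\in\Ft$, and outputs $\ip{A}{B}+c$. For instance, any Boolean function of two $128$-bit inputs is computed privately with $258$ qubits.
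\end{example}

\begin{example}($k=3$)
This example shows the identity behind the construction. List the eight strings of $\{0,1\}^3$ in some order, and let $e$ be the first one. Party $i$ sees only the relative order of strings that differ in coordinate $i$. Let $E_I=1$ if some string that is all ones on $I$ precedes every string that is all zeros on $I$, and let $E_I=0$ otherwise. Every party in $I$ can see $E_I$. Over the integers, $e_1e_2e_3=\phi_1+\phi_2+\phi_3$, where
\begin{align*}
\phi_1&=E_{123}(E_{12}E_1+E_{13}E_1-E_{12}-E_1+1),\\
\phi_2&=E_{123}(E_{12}E_2+E_{23}E_2-E_{23}-E_2),\\
\phi_3&=E_{123}(E_{13}E_3+E_{23}E_3-E_{13}-E_3).
\end{align*}
Party $i$ can evaluate $\phi_i$, so a product across the parties has become a sum of local terms. The resulting protocol costs $48(n+1)^2$ bits for every three-party function. A universal unassisted protocol needs at least $4^n$ qubits.
\end{example}

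\appendices

\section{An Identity for Ordered Lists}\label{app:order}
In this appendix, bits are treated as the integers $0$ and $1$. Let $\mathcal{O}$ be the set of linear orders of $\{0,1\}^k$. For $\pi\in\mathcal{O}$, the \textit{view} $v_i(\pi)$ is the set of pairs $(e,e')$ such that $e_i\neq e'_i$ and $e$ precedes $e'$ in $\pi$. Let $\mathcal{V}_i=v_i(\mathcal{O})$, and put $\mathrm{AND}(e)=\prod_{i=1}^k e_i$.

\begin{lemma}\label{lem:order}
There are functions $\phi_i:\mathcal{V}_i\to\mathbb{Z}$ such that every $\pi\in\mathcal{O}$ satisfies
\begin{align}
\mathrm{AND}(\mathrm{first}(\pi))=\sum_{i=1}^k\phi_i(v_i(\pi)).
\end{align}
\end{lemma}

\begin{proof}
Let $e=\mathrm{first}(\pi)$ and $e^I=\prod_{i\in I}e_i$, with $e^\emptyset=1$. For nonempty $I\subseteq[k]$, let $E_I$ indicate that some string that is all ones on $I$ precedes every string that is all zeros on $I$. Two such strings differ in every coordinate of $I$. Hence $E_I$ is a function of $v_i(\pi)$ for each $i\in I$. We claim that
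\begin{align}
e^I=E_I\Big(e^I-\prod_{i\in I}(e_i-1)\Big). \label{eq:rec}
\end{align}
If $e$ is all ones on $I$, then $E_I=1$ and both sides equal $1$. If $e$ is all zeros on $I$, then $E_I=0$ and both sides vanish. In the remaining case, both products vanish. Expanding (\ref{eq:rec}) gives
\begin{align}
e^I=\sum_{J\subsetneq I}(-1)^{|I|-|J|+1}E_I\,e^J. \label{eq:rec2}
\end{align}

We show by induction on $|I|\geq1$ that $e^I$ is a sum of integer-valued functions, each depending on a single view $v_i$ with $i\in I$. The term $J=\emptyset$ in (\ref{eq:rec2}) is such a function. For $J\neq\emptyset$, the inductive hypothesis writes $e^J$ as a sum of functions of single views $v_i$ with $i\in J$. Since $J\subset I$, multiplying by $E_I$ preserves this form. The case $I=[k]$ is the lemma.
\end{proof}

For $e\in\{0,1\}^k$, consider the operation that moves $e$ to the front of the list. It changes the view $v_i$ by putting $e$ first in every pair that contains $e$, and it leaves the other pairs alone. It therefore induces a map on $\mathcal{V}_i$. Let $P_e$ and $P_{i,e}$ be the linear extensions of these maps to $\mathbb{Z}^{\mathcal{O}}$ and $\mathbb{Z}^{\mathcal{V}_i}$, and define the integer matrices
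\begin{align}
R_e=2P_e-\mathrm{Id},\qquad R_{i,e}=2P_{i,e}-\mathrm{Id}.
\end{align}
Move-to-front maps and their partially commutative quotients are familiar from the theory of left regular bands \cite{Brown,MSS}, which suggested this construction. We need only the following facts.

\begin{lemma}\label{lem:reflect}
\begin{enumerate}[label=(\alph*)]
\item $R_{i,e}^2=\mathrm{Id}$.
\item If $e_i=e'_i$, then $R_{i,e}$ and $R_{i,e'}$ commute.
\item Let $M$ be a positive integer. If $R_{i,e^{(1)}}\cdots R_{i,e^{(\ell)}}\equiv\mathrm{Id}\pmod M$ for every $i\in[k]$, then
\begin{align}
2\sum_{j=1}^{\ell}(-1)^{j-1}\mathrm{AND}(e^{(j)})\equiv0\pmod M. \label{eq:alt}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Moving $e$ to the front twice is the same as doing it once. Thus $P_{i,e}^2=P_{i,e}$, which gives (a). If $e\neq e'$ and $e_i=e'_i$, then no pair in the view $v_i$ contains both $e$ and $e'$. The two moves then act on disjoint sets of pairs, which gives (b).

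For (c), let $\Lambda_i:\mathbb{Z}^{\mathcal{O}}\to\mathbb{Z}^{\mathcal{V}_i}$ be the linear extension of $v_i$, so that $\Lambda_iR_e=R_{i,e}\Lambda_i$. For $\nu\in\mathbb{Z}^{\mathcal{O}}$, define
\begin{align}
\xi(\nu)=\sum_{\pi}\nu(\pi)\,\mathrm{AND}(\mathrm{first}(\pi))=\sum_{i}\ip{\phi_i}{\Lambda_i\nu},
\end{align}
where the second equality is Lemma~\ref{lem:order}. Let $\nu_0$ be the basis vector of an order that begins with the all-zero string, and let $\nu_1=R_{e^{(1)}}\cdots R_{e^{(\ell)}}\nu_0$. By hypothesis, $\Lambda_i\nu_1\equiv\Lambda_i\nu_0\pmod M$ for all $i$. Hence $\xi(\nu_1)\equiv\xi(\nu_0)=0\pmod M$.

Each $R_e$ preserves the sum of the coordinates. If the coordinates of $\nu$ sum to $1$, then $\xi(P_e\nu)=\mathrm{AND}(e)$, and so
\begin{align}
\xi(R_e\nu)=2\,\mathrm{AND}(e)-\xi(\nu).
\end{align}
Applying this $\ell$ times shows that $\xi(\nu_1)$ is the left side of (\ref{eq:alt}).
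\end{proof}

\section{Proof of Theorem~\ref{thm:share}}\label{app:share}
Let $\cC$ be an $\Ft$-linear space of functions $\cX\to\Ft$. Call $F$ \textit{$\cC$-shareable} if the conclusion of Theorem~\ref{thm:share} holds with outcomes $\alpha_i\in\cC$. A sum of $\cC$-shareable functions is $\cC$-shareable, because the parties can use independent states and add their outcomes. The next lemma is used for both Theorem~\ref{thm:share} and Theorem~\ref{thm:many}.

\begin{lemma}\label{lem:lift}
Let $S\subseteq\cX$, and let
\begin{align}
f(x)=\sum_{t\in\mathcal{T}}c_t\prod_{i=1}^k y_{t,i}(x_i), \label{eq:f}
\end{align}
where $\mathcal{T}$ is finite, $c_t\in\mathbb{Q}$, and $y_{t,i}:\Ft^n\to\{0,1\}\subset\mathbb{Z}$. Write $y_t(x)=(y_{t,1}(x_1),\ldots,y_{t,k}(x_k))$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $f$ takes integer values on $S$;
\item for all $t\in\mathcal{T}$ and $e\in\{0,1\}^k$, the indicator of $S_{t,e}=\{x\in S:y_t(x)=e\}$ belongs to $\cC$.
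\end{enumerate}
Let $F=f\bmod 2$ on $S$, and $F=0$ elsewhere. Then $F$ is $\cC$-shareable.
\end{lemma}

\begin{proof}
\textit{Step 1: The groups.}
Choose a positive integer $K$ with $Kc_t\in\mathbb{Z}$ for all $t$, and let $M=4K$. For $x\in S$, define the block-diagonal matrix
\begin{align}
g_i(x)=\bigoplus_{t\in\mathcal{T}}R_{i,y_t(x)}\ \bmod M.
\end{align}
For $x\notin S$, let $g_i(x)=\mathrm{Id}$. By Lemma~\ref{lem:reflect}(a), $g_i(x)^2=\mathrm{Id}$. These matrices generate a finite group $G_i$. Let $H\leq G_1\times\cdots\times G_k$ be generated by the elements $g(x)=(g_1(x),\ldots,g_k(x))$, $x\in\cX$.

\textit{Step 2: The character.}
We claim that
\begin{align}
g(x^{(1)})\cdots g(x^{(\ell)})=1\ \Longrightarrow\ \sum_{j}F(x^{(j)})=0 \text{ in }\Ft. \label{eq:rel}
\end{align}
Inputs outside $S$ affect neither side, so we may assume that all $x^{(j)}$ lie in $S$. Applying Lemma~\ref{lem:reflect}(c) to the block $t$ gives
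\begin{align*}
2\sum_{j}(-1)^{j-1}\mathrm{AND}(y_t(x^{(j)}))\equiv0\pmod{4K}.
\end{align*}
Multiply by the integer $Kc_t$ and sum over $t$. By (\ref{eq:f}),
\begin{align*}
2K\sum_j(-1)^{j-1}f(x^{(j)})\equiv0\pmod{4K}.
\end{align*}
The values $f(x^{(j)})$ are integers by (i). Their alternating sum is even, so their sum is even. This proves (\ref{eq:rel}).

Each generator is its own inverse, so every $h\in H$ can be written as $g(x^{(1)})\cdots g(x^{(\ell)})$. Set $\chi(h)=(-1)^{\sum_jF(x^{(j)})}$. If two words represent $h$, then the first followed by the reverse of the second represents $1$. By (\ref{eq:rel}), they give the same value of $\chi(h)$. Thus $\chi:H\to\{\pm1\}$ is a well-defined homomorphism.

\textit{Step 3: The state.}
Party $i$ holds a register with orthonormal basis $\{\ket{h_i}:h_i\in G_i\}$, and the joint state is (\ref{eq:state}). Define $U_i(x)\ket{h_i}=\ket{g_i(x)h_i}$. This operator is unitary and squares to the identity, so it is an observable with outcomes $\pm1$. Substituting $h\mapsto g(x)h$ in (\ref{eq:state}) gives
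\begin{align}
U_1(x)\otimes\cdots\otimes U_k(x)\ket{\Psi}=(-1)^{F(x)}\ket{\Psi}. \label{eq:stab}
\end{align}

\textit{Step 4: The measurements.}
Party $i$ with input $x_i$ considers the slice $\cX'=\{x'\in\cX:x'_i=x_i\}$. For each $t$, the $i$th coordinate of $y_t(x')$ is constant on $\cX'$. By Lemma~\ref{lem:reflect}(b), the elements $g_i(x')$ with $x'\in\cX'$ commute, and hence so do the observables $U_i(x')$. The party measures all of them and records the outcomes as $(-1)^{\alpha_i(x')}$. The true input $x$ lies in every party's slice. Therefore (\ref{eq:stab}) gives $\sum_i\alpha_i(x)=F(x)$ with probability one.

\textit{Step 5: The outcomes lie in $\cC$.}
Let $T\subseteq\cX'$ satisfy $\sum_{x'\in T}c(x')=0$ for all $c\in\cC$. By (ii), $|T\cap S_{t,e}|$ is even for all $t$ and $e$. The block $t$ of $\prod_{x'\in T}g_i(x')$ is then a product of commuting involutions, each occurring an even number of times. Hence $\prod_{x'\in T}U_i(x')=\mathrm{Id}$, which forces $\sum_{x'\in T}\alpha_i(x')=0$. This shows that
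\begin{align*}
\alpha_i\in\big((\cC|_{\cX'})^\perp\big)^\perp=\cC|_{\cX'}.
\end{align*}
Party $i$ outputs any element of $\cC$ that extends $\alpha_i$.
\end{proof}

The passage from a condition such as (\ref{eq:rel}) to a perfect entangled strategy is a known method for nonlocal games \cite{CLS,BHK}. The new part is the construction of finite groups that satisfy this condition for an arbitrary $F$.

\begin{proof}[Proof of Theorem~\ref{thm:share}]
Let $S=\cX$, let $\cC$ be the space of multi-affine functions, and let $f$ be $F$ regarded as a function with values in $\{0,1\}\subset\mathbb{Z}$. Its Fourier expansion is
\begin{align}
f(x)=\sum_{l\in\cX}\hat f(l)\prod_{i=1}^k\Big(1-2\big(\ip{l_i}{x_i}\bmod 2\big)\Big),
\end{align}
with $\hat f(l)\in2^{-kn}\mathbb{Z}$. Multiplying out gives the form (\ref{eq:f}), in which each $y_{t,i}$ is either the constant $1$ or a nonzero $\Ft$-linear form. Condition (i) of Lemma~\ref{lem:lift} is clear. Over $\Ft$, the indicator of $S_{t,e}$ equals $\prod_i(y_{t,i}(x_i)+e_i+1)$, which is multi-affine. So (ii) holds, and the lemma applies.
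\end{proof}

Here we may take $|\mathcal{T}|\leq2^{kn}$ and $K=2^{kn}$. Since $|\mathcal{V}_i|\leq(2^k)!$, each party holds at most $2^{kn}((2^k)!)^2(kn+2)$ qubits of $\ket{\Psi}$.

\section{Proof of Theorem~\ref{thm:main}}\label{app:psm}
The parties first perform the measurements of Theorem~\ref{thm:share}. They then deliver the sum (\ref{eq:share}) using fresh randomness. We show that, for every fixed input and every fixed set of measurement outcomes, the messages depend only on this sum. The second stage does not involve $F$, so both privacy and universality follow.

\subsection{Two Parties}
After substituting its own input into $\alpha_i$, party $i$ knows $a_i\in\Ft^n$ and $b_i\in\Ft$ such that
\begin{align}
F(x)=\ip{a_1}{x_2}+b_1+\ip{a_2}{x_1}+b_2. \label{eq:affine}
\end{align}
With shared uniform $r,s\in\Ft^n$, the parties form
\begin{align*}
w_1&=\big(a_1+r,\ x_1+s,\ b_1+\ip{a_1+r}{x_1+s}\big),\\
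w_2&=\big(a_2,\ x_2,\ b_2+\ip{a_2}{x_2+s}+\ip{r}{x_2}\big).
\end{align*}
Write $w_1+w_2=(A,B,c)$. Expanding $\ip{A}{B}$ and using (\ref{eq:affine}) gives $\ip{A}{B}+c=F(x)$. The masks make $(A,B)$ uniform. Hence the distribution of $w_1+w_2$ depends only on $F(x)$, and it remains to deliver this sum of $2n+1$ bits and nothing else.

With classical messages, party $i$ sends $w_i+p$, where $p\in\Ft^{2n+1}$ is a shared uniform pad. The two messages are uniform subject to their sum. The cost is $4n+2$ bits.

With quantum messages, we use distributed superdense coding \cite{SH,Nsum}. Append a zero to each $w_i$, and split it into $n+1$ pairs of bits $(u_{i,j},u'_{i,j})$. The parties share $n+1$ further Bell pairs. Party $i$ applies the Pauli operator $\mathsf{X}^{u_{i,j}}\mathsf{Z}^{u'_{i,j}}$ to its half of pair $j$ and sends that qubit. Up to a global phase, pair $j$ is now the Bell state labeled $(u_{1,j}+u_{2,j},\,u'_{1,j}+u'_{2,j})$. The received state thus depends only on $w_1+w_2$, and Bell measurements recover this sum. The cost is $2n+2$ qubits. This proves (\ref{eq:two}).

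\subsection{Any Number of Parties}
The following lemma is a standard use of information-theoretic garbling \cite{Yao,Kol}. We include a proof to fix the constant.

\begin{lemma}\label{lem:garble}
Suppose party $i$ holds bits $u_{i,1},\ldots,u_{i,L}$. The function $\sum_{\ell=1}^L\prod_{i=1}^ku_{i,\ell}$ over $\Ft$ has an unassisted protocol with $L(k+1)^2$ classical bits.
\end{lemma}

\begin{proof}
Let $r_1,\ldots,r_L$ be shared bits, uniform subject to having sum zero. The bits $z_\ell=r_\ell+\prod_iu_{i,\ell}$ are uniform subject to having the desired sum. It therefore suffices to deliver each $z_\ell$, with independent randomness, by messages whose distribution depends only on $z_\ell$. Fix $\ell$ and drop it from the notation.

For $0\leq j<k$, the parties share independent uniform $p_j\in\Ft$ and $\kappa_{j,0},\kappa_{j,1}\in\Ft^{k-j}$. For $w\in\Ft$, define the labels
\begin{align*}
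\lambda_j(w)=(w+p_j,\ \kappa_{j,w+p_j}),\qquad \lambda_k(w)=w+r.
\end{align*}
Party $j+1$ sends the two strings
\begin{align*}
\gamma_{j,c}=\kappa_{j,c}+\lambda_{j+1}\big((c+p_j)u_{j+1}\big),\qquad c\in\Ft,
\end{align*}
and party~1 also sends $\lambda_0(1)$. The total length is $(k+1)+2\sum_{j=0}^{k-1}(k-j)=(k+1)^2$.

Let $w_0=1$, $w_j=u_1\cdots u_j$ and $c_j=w_j+p_j$. From $\lambda_j(w_j)=(c_j,\kappa_{j,c_j})$, the referee computes $\gamma_{j,c_j}+\kappa_{j,c_j}=\lambda_{j+1}(w_{j+1})$. After $k$ steps it has $\lambda_k(w_k)=z$.

For privacy, fix the inputs and $r$. The labels $\lambda_j(w_j)$ and the unused pads $\kappa_{j,c_j+1}$, for $j<k$, are jointly uniform. These labels and $z$ determine the strings $\gamma_{j,c_j}$. Given the labels, each remaining string $\gamma_{j,c_j+1}$ is the unused pad of level $j$ plus a function of unused pads of higher levels. So the remaining strings are jointly uniform, and the distribution of all messages depends only on $z$.
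\end{proof}

After party $i$ substitutes $x_i$, the function $\alpha_i$ is a linear combination of $(n+1)^{k-1}$ fixed monomials in the other inputs, with coefficients known to party $i$. Each term is a product of $k$ bits, one known to each party, where an absent factor counts as $1$. Lemma~\ref{lem:garble} with $L=k(n+1)^{k-1}$ proves (\ref{eq:main}). \hfill$\square$

\section{Proof of Theorem~\ref{thm:converse}}\label{app:converse}
(i) This is the superdense coding bound across the cut around party $i$. Let $W$ be its message, and let $D$ consist of the other parties' initial shares. Two values of $x_i$ can be told apart perfectly from $WD$, by completing the protocol with inputs that separate them. The corresponding states of $WD$ thus have mutually orthogonal supports. The state of $D$ does not depend on $x_i$. For a uniform input $X_i$, it follows that
\begin{align*}
n=I(X_i;WD)=H(W|D)-H(W|DX_i).
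\end{align*}
The right side is at most $2\log\dim W$, and at most $\log\dim W$ when $W$ is classical. Summing over $i$ proves (i).

(ii) We use the counting argument known from simultaneous messages \cite{BGKL}. Suppose the family costs $q$ qubits. For each $F$, draw the shared string once, and prepare the message of every party for every one of its $2^n$ inputs. This is possible because the shared string is classical. The result is a state $\sigma_F$ on $2^nq$ qubits. For any $x$, the referee's measurement on the registers selected by $x$ returns $F(x)$, and this measurement does not depend on $F$. Hence the $2^{2^{kn}}$ states $\sigma_F$ have mutually orthogonal supports, and $2^nq\geq2^{kn}$. \hfill$\square$

\section{Proof of Theorem~\ref{thm:many}}\label{app:many}
We split a test for zero Hamming distance into two tests of low degree over different fields. This idea is due to Barrington, Beigel and Rudich \cite{BBR}, and also underlies the retrieval scheme of \cite{DG}.

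Partition the $m$ input bits into $w=\lceil m/b\rceil$ blocks of at most $b=\lceil\log m\rceil$ bits. Let $q$ be a power of two with $\sqrt w\leq q<2\sqrt w$. Put $d=\lfloor w/q\rfloor$ and $\Delta=q-1+d\leq3\sqrt w$. Let $\cC$ be spanned by the monomials that involve at most $\Delta$ blocks. The number of these monomials is
\begin{align}
L_0\leq(w+1)^{\Delta}2^{b\Delta}=2^{O(\sqrt{m\log m})}.
\end{align}

Fix $z\in\cX$, and let $\delta(x)$ count the blocks on which $x$ and $z$ differ. Define
\begin{align*}
S=\{x:q\text{ divides }\delta(x)\},\qquad f(x)=\prod_{j=1}^{d}\Big(1-\frac{\delta(x)}{jq}\Big).
\end{align*}
Then $z\in S$, $f(z)=1$, and $f$ vanishes on the rest of $S$. This gives condition (i) of Lemma~\ref{lem:lift}.

Since $\delta$ is a sum of functions of single blocks, $f$ is a rational combination of monomials that each involve at most $d$ blocks. Grouping the bits of each monomial by party puts $f$ in the form (\ref{eq:f}), with each $y_t$ depending on at most $d$ blocks. By Lucas' theorem, the indicator of $S$ equals $\sum_{j=0}^{q-1}\binom{\delta(x)}{j}\bmod2$. The term $\binom{\delta(x)}{j}$ counts the sets of $j$ blocks on all of which $x$ and $z$ differ, so it is a sum of functions of $j$ blocks. Therefore the indicator of $S_{t,e}$ is a sum of functions of at most $\Delta$ blocks, and condition (ii) holds.

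By Lemma~\ref{lem:lift}, the indicator of $\{z\}$ is $\cC$-shareable. Summing over $z\in F^{-1}(1)$ shows that every $F$ is $\cC$-shareable. The sum $\sum_i\alpha_i(x)$ consists of $kL_0$ products of locally known bits. Lemma~\ref{lem:garble} delivers it with $k(k+1)^2L_0=2^{O(\sqrt{m\log m})}$ bits, by a procedure that does not depend on $F$. \hfill$\square$

\end{document}
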